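\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title[Stationary measures on moduli space]
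{Stationary measures for Zariski dense random walks on moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a probability measure on $SL(2,\R)$ with finite first moment whose support generates a Zariski dense subgroup. We show that an ergodic $\mu$-stationary measure on a stratum of translation surfaces is either affine or carried by finitely many isotropic leaves, whose directions are defined over the trace field of $\mu$. We deduce that ergodic stationary measures are invariant, and linear in period coordinates, for every such $\mu$ in genus at most three, and for every such $\mu$ on $SL(2,\Z)$ in all genera. In genus $g$, invariance is left open only when all traces are algebraic integers and the trace field has degree between $2$ and $g-2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge1$ and a partition $\alpha$ of $2g-2$. The stratum $\cH_1(\alpha)$ consists of the pairs $(M,\omega)$ of area one in which $M$ is a Riemann surface and the holomorphic $1$-form $\omega$ vanishes to the orders $\alpha$ on a finite nonempty set $\Sigma$. Order zero is allowed. Put $V=H^1(M,\Sigma;\R)$, let $p:V\to H^1(M;\R)$ be the natural map, and let $\ip\cdot\cdot$ be the pullback to $V$ of the intersection form. The class $[\omega]\in V\otimes\C$ gives local period coordinates.

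The group $G=SL(2,\R)$ acts on the stratum. An ergodic $G$-invariant probability measure is \emph{affine} if the cone over it is Lebesgue measure on a properly immersed submanifold cut out locally by real linear equations in the periods \cite[Definition 1.1]{EM}. Let $P$ be the upper triangular group generated by $g_t=\operatorname{diag}(e^t,e^{-t})$ and the unipotent group $N$.

\begin{theorem}[Eskin--Mirzakhani {\cite[Theorem 1.4]{EM}}]\label{t:EM}
An ergodic $P$-invariant probability measure on $\cH_1(\alpha)$ is $G$-invariant and affine.
\end{theorem}

Given a probability measure $\mu$ on $G$, a probability measure $\nu$ on the stratum is \emph{$\mu$-stationary} if $\nu=\int\gamma\nu\,d\mu(\gamma)$. An equivalent form of Theorem~\ref{t:EM} says that ergodic $\mu$-stationary measures are affine when $\mu$ is compactly supported, $SO(2)$-invariant and absolutely continuous \cite[Theorem 1.6]{EM}. We remove these three hypotheses.

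\head{Standing assumption.} We have $\int\log\|\gamma\|\,d\mu(\gamma)<\infty$, and $\supp\mu$ generates a Zariski dense subgroup of $G$.
\medskip

New measures now appear. For instance, $SL(2,\Z)$ permutes finite sets of square-tiled surfaces, and it preserves Lebesgue measure on the covers of a fixed square torus with moving branch points.

\begin{definition}
A \emph{sheet} is an affine space $[\omega]+K\otimes\C$, where $K\subset V$ is isotropic and orthogonal to $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. An \emph{isotropic leaf} is a maximal connected immersed submanifold of $\cH_1(\alpha)$ which is locally an open subset of a sheet. A probability measure is \emph{linear} if it is carried by finitely many isotropic leaves and is, on each of them, locally a constant multiple of Lebesgue measure.
\end{definition}

The two examples above are linear, with $K=0$ and $K=\ker p$.

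\subsection{The main theorems}
Call $\mu$ \emph{integral} if it is purely atomic and every element of the group $\Gamma$ generated by its atoms has an algebraic integer as its trace. Its \emph{trace field} is then $\kk=\Q(\operatorname{tr}\gamma^2:\gamma\in\Gamma)$.

\begin{theorem}\label{t:main}
Let $\nu$ be an ergodic $\mu$-stationary measure on $\cH_1(\alpha)$. Then $\nu$ is invariant under $\supp\mu$ and is affine or linear, except possibly when $\mu$ is integral and $2\le[\kk:\Q]\le g-2$.
\end{theorem}

\begin{corollary}
Every ergodic $\mu$-stationary measure is invariant, and is affine or linear, in each of the following cases:
\begin{itemize}
\item[(a)] $g\le3$, and $\mu$ is arbitrary;
\item[(b)] $g$ is arbitrary, and $\mu$ is carried by $SL(2,\Z)$, or by $SL(2,\Q)$.
\end{itemize}
\end{corollary}

Theorem~\ref{t:main} follows from a structure theorem which has no exceptions.

\begin{theorem}\label{t:structure}
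There are only countably many ergodic $\mu$-stationary measures on $\cH_1(\alpha)$. If such a measure $\nu$ is not affine, then:
\begin{itemize}
\item[(a)] $\mu$ is integral and $[\kk:\Q]\le g$.
\item[(b)] $\nu$ is carried by finitely many isotropic leaves, which are permuted by $\Gamma$. Their subspaces $K$ are defined over $\kk$.
\item[(c)] If $p(K)$ is defined over $\Q$, then $\nu$ is $\Gamma$-invariant and linear.
\item[(d)] If $p(K)$ is not defined over $\Q$, then $2\le[\kk:\Q]\le g-2$.
\end{itemize}
\end{theorem}

An absolutely continuous $\mu$ is not integral, so (a) contains \cite[Theorem 1.6]{EM}.

\head{What is not proved.} We expect Theorem~\ref{t:main} to hold without its exception, but we do not prove this. In case (d) the conditional measures along unstable leaves are still Lebesgue on $K$ (Proposition~\ref{p:leb}). The one missing fact is that the monodromy preserves volume on $K$ (see Proposition~\ref{p:inv}).

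\section{Outline of the paper}

\subsection{Some notes on the proofs}
The model for these results is the theorem of Benoist and Quint \cite{BQ} on homogeneous spaces; see also \cite{BFLM} for tori and \cite{BR} for surface diffeomorphisms. The closest earlier work is that of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR}. They extend Theorem~\ref{t:EM} to products of strata. They also prove that a stationary measure for a finitely supported walk by diffeomorphisms is invariant, provided that no invariant measurable subbundle has a negative sum of Lyapunov exponents.

For $P$-invariant measures on strata, this proviso comes from Forni's subharmonicity, by averaging over circles. That argument is unavailable when the stationary measure on $\PP^1(\R)$ is singular, as it is for every finitely supported Zariski dense walk on a discrete group \cite{Be}. We do not verify the proviso, and we do not use the factorization method of \cite{EM,BEFR}.

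\head{Step 1.} The past carries only $o(n)$ information about the next $n$ steps of a trajectory. It follows that the projection of $\nu$ along any typical stable direction looks, at most scales, like the unstable conditional measure (\S\S\ref{s:hyp}--\ref{s:cond}). This is related to the asymptotic product structure of \cite{BPS} and to Hochman's analysis of component measures \cite{H}.

\head{Step 2.} Two such projections are matched by a symplectic transvection which depends on the past. Comparing two pasts produces a symmetry of the conditional measure. A covering argument then shows that either Theorem~\ref{t:EM} applies, or the conditional measures are Lebesgue along a zero-dimensional family of sheets (\S\S\ref{s:cover}--\ref{s:leb}). Turning the absence of drift into a covering estimate is an idea of Ratner \cite{R}. A covering organized by good times also appears in Solan's recent work on horocycle invariant measures \cite{S}.

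\head{Step 3.} Liouville's inequality shows that the family of sheets is countable (\S\ref{s:arith}). Compare the passage from small entropy to algebraic approximation in \cite{BV}. The Galois-theoretic argument which follows adapts Wright's \cite{W}.

\head{Step 4.} The basin of $\nu$ has positive volume in its leaves. If that volume is invariant, so is $\nu$ (\S\ref{s:proof}).

\subsection{Notational conventions}
We work on a finite cover $X$ of the stratum which is a manifold and on which the points of $\Sigma$ are labelled. An ergodic stationary measure on the stratum is the image of one on $X$, and our conclusions pass to the image. Fix an ergodic $\mu$-stationary measure $\nu$ on $X$.

Let $\Delta$ be the group of automorphisms of $V$ which preserve the integer lattice and $\ip\cdot\cdot$ and fix $\ker p$ pointwise. Choose a marking of each $x\in X$ in a Borel way. The Kontsevich--Zorich cocycle $A(\gamma,x)$ then takes values in $\Delta$. We record the periods of $x$ as the linear map $x:\R^2\to V$ given by $x(e)=[e_1\operatorname{Im}\omega-e_2\operatorname{Re}\omega]$. Thus
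\[
\ip{x(e)}{x(e')}=\det(e,e'),\qquad \gamma x=A(\gamma,x)\circ x\circ\gamma^{-1}.
\]
A sheet has the form $x+\Hom(\R^2,K)$. By composition, $\Delta$ acts on sheets on the left, and $G$ acts freely on the right.

Fix a Euclidean norm $|\cdot|$ on $V$. The AGY norm $\|v\|_x$ is the supremum of $|v(s)|/\operatorname{length}(s)$ over the saddle connections $s$ of $x$. The map $A(\gamma,x)$ distorts it by at most $\|\gamma\|$. A displacement of small AGY norm can be carried out in period coordinates, and it moves the point by a comparable AGY distance \cite[Proposition 5.3]{AG}.

The image of a measure $\lambda$ under a map $A$ is written $A\lambda$, and $\propto$ means equality up to a positive scalar. A statement holds \emph{off a small set} if it holds, with uniform $O(\cdot)$ and $o(\cdot)$ terms, outside sets of arbitrarily small measure. We use the theorems of Egorov and Lusin in this way without comment.

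\section{Hyperbolic properties of the random walk}\label{s:hyp}

Write points of $G^{\Z}\times X$ as $z=(b,a,x)$, with past $b=(\gamma_k)_{k\le0}$ and future $a=(\gamma_k)_{k\ge1}$. Let $T$ shift the sequence and send $x$ to $\gamma_1x$. Under the probability measure $\bP$, the $\gamma_k$ are independent with law $\mu$, and $x$ has conditional law $\nu_b=\lim\gamma_0\cdots\gamma_{-n}\nu$. Then $\bP$ is $T$-invariant and ergodic, and $a$ is independent of $(b,x)$. Put $z_n=T^nz=(b_n,a_n,x_n)$, $\gamma^{(n)}=\gamma_n\cdots\gamma_1$ and $A_n=A(\gamma^{(n)},x)$. Extend these cocycles to $n<0$ as usual.

The Lyapunov exponent $\sigma$ of $\mu$ is positive \cite{Fu}. Let $\ell_b$ and $\ell_a$ be the expanding and contracting Oseledets lines in $\R^2$. Their laws $\kappa^+$ and $\kappa^-$ are the Furstenberg measures of $\mu$ and of its inverse. These are exact dimensional, with dimension equal to the Furstenberg entropy divided by $2\sigma$ (\cite{L}, \cite[\S3]{HS}). The entropy is positive because they are not invariant. So there is $s>0$ such that, off a small set,
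\begin{equation}\label{e:frost}
\kappa^+(B(\ell_b,r))=O(r^s),\qquad \kappa^-(B(\ell_a,r))=O(r^s).
\end{equation}

Choose a unit vector $e_b\in\ell_b$, and let $f\in\ell_a$ satisfy $\det(f,e_b)=1$. Define $\rho_n$ by $\gamma^{(n)}e_b=\rho_ne_{b_n}$, so that $|\rho_n|=e^{\sigma n+o(n)}$. Put
\[
\xi=x(f),\qquad\eta=x(e_b),\qquad W=\eta^\perp,\qquad D_n=\rho_nA_n|_W .
\]
Write $\xi_n,\eta_n$ for the values at $z_n$. Then $\ip\xi\eta=1$, $A_n\eta=\rho_n\eta_n$ and $A_n\xi=\rho_n^{-1}\xi_n$.

For $w\in W$, let $x+w$ be the surface with periods $x+\det(\cdot,e_b)w$, and put $z+w=(b,a,x+w)$. These points form the unstable leaf of $z$. We have $T^n(z+w)=z_n+D_nw$, and passing from $z$ to $z+w$ replaces $(\xi,\eta)$ by $(\xi+w,\eta)$. The line $x+\R\eta$ is the orbit of the unipotent group $N_b$ fixing $e_b$.

Call a set of points $z$ \emph{bounded} if $x$ stays in a compact set and the periods, $f$, and the ratios between $|\cdot|$ and $\|\cdot\|_x$ are bounded on it.

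\begin{lemma}\label{l:gap}
There is $c>0$ such that the exponents of $A_n$ on $\{\xi,\eta\}^\perp$ lie in $(-\sigma+2c,\sigma-2c)$. Thus $D_n$ has positive exponents, and $\R\eta$ is its top Oseledets space. For almost every $z$, and all $n\ge0$ with $z_n$ in a given bounded set,
\begin{equation}\label{e:rank1}
\begin{split}
A_ny&=\rho_n\bigl(\ip\xi y\eta_n+O(e^{-2cn}|y|)\bigr),\\
A_n^{-1}y&=\rho_n\bigl(\ip y{\eta_n}\xi+O(e^{-2cn}|y|)\bigr).
\end{split}
\end{equation}
The same holds for the cocycle from $z_{-n}$ to $z$.
\end{lemma}

\begin{proof}
The frame $(e_b,-f)$ conjugates $\gamma_1$ to $\operatorname{diag}(\rho_1,\rho_1^{-1})$. By \cite[Lemma 2.1]{BQ}, the integrable function $\log|\rho_1|$, having positive mean, is cohomologous to a positive integrable function $\vartheta$. So there is $H=H(b,a)\in G$, taking the horizontal axis to $\ell_b$, with $\gamma_1H=\pm(H\circ T)g_\vartheta$. Consequently
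\begin{equation}\label{e:susp}
\bar\nu=\frac1{2\sigma}\,\bE\int_0^\vartheta g_t\bigl(H^{-1}\nu_b+(-H)^{-1}\nu_b\bigr)\,dt
\end{equation}
is a $g_t$-invariant probability measure. The exponents of $A_n$ are $\sigma$ times the Kontsevich--Zorich exponents of $\bar\nu$. For every ergodic $g_t$-invariant probability measure, the extreme exponents $\pm1$ are simple \cite[Corollary 2.2]{Fo}, and $\ker p$ contributes only zeros. This gives $c$. Now \eqref{e:rank1} follows by writing $y=\ip y\eta\xi+\ip\xi y\eta+y_\perp$, and similarly at $z_n$.
\end{proof}

\begin{lemma}\label{l:N}
If $\nu_b$ is $N_b$-invariant for almost every $b$, then $\nu$ is affine.
\end{lemma}

\begin{proof}
Each measure averaged in \eqref{e:susp} is $N$-invariant, so $\bar\nu$ is $P$-invariant. By Theorem~\ref{t:EM} its $P$-ergodic components are $G$-invariant, and by the Mautner phenomenon they are $N$-ergodic. The ergodic decomposition under $N$ is unique, so almost every $H^{-1}\nu_b$ is an average of $G$-invariant measures. Hence $\nu$ is $G$-invariant. It is $G$-ergodic, hence $P$-ergodic, hence affine.
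\end{proof}

\head{Itineraries and plaques.} The following construction is a variant of \cite{LS}. Let $\cC$ be the intersection of $X$ with a small Euclidean ball in a period chart, with $\nu(\cC)>0$. Choose its radius so that the $r$-neighborhood of $\partial\cC$ has $\nu$-measure $O(r)$; almost every radius will do. Take the marking to be continuous near $\overline\cC$.

If $x_k\notin\cC$, put $Q_k(z)=*$. Otherwise put $Q_k(z)=A_kA_j^{-1}$, where $j<k$ is the time of the previous visit to $\cC$. By Kac's formula, $\log\|Q_0\|$ is integrable on $\{x\in\cC\}$. The number of integer matrices of norm at most $r$ is polynomial in $r$, so $Q_0$ has finite entropy.

For almost every $z$, the point $z+w$ is defined for all $w\in W$, since $D_{-n}w\to0$. The \emph{cell of level $k$} is
\[
\cP_k(z)=\{w\in W:\ Q_j(z+w)=Q_j(z)\text{ for all }j\le k\}.
\]
The cells form nested countable partitions of the leaf, and $D_k\cP_k(z)=\cP_0(z_k)$.

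By the Borel--Cantelli lemma, the distance from $x_{-n}$ to $\partial\cC$ is at least $e^{-o(n)}$. Since $D_{-n}$ contracts exponentially, $\cP_0(z)$ is a neighborhood of $0$. If $w\in\cP_0(z)$, then at remote past visits to $\cC$ the points $x_j$ and $x_j+D_jw$ are joined by a segment inside $\cC$. This persists up to time $0$, because their coordinates evolve by the same matrices. So $\cP_0(z)$ is bounded. By recurrence, $\cP_k(z)$ shrinks to $0$ as $k\to\infty$ and exhausts $W$ as $k\to-\infty$.

For $x\in\cC$, the \emph{plaque} of $z$ is $Y=\{b\}\times(x+\cP_0(z))$. The plaques are the atoms of the partition of $\{x\in\cC\}$ by the values of $b$, $(Q_k)_{k\le0}$ and $\eta$. Let $m_Y$ be the conditional law of $x$ on $Y$. For a fixed future $a$, the \emph{$n$-cylinder} $Z^a_n(x)$ is the set of points of $\cC$ having the same $Q_1,\dots,Q_n$ as $x$.

\begin{lemma}\label{l:info}
For almost every $z$ with $x\in\cC$,
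\[
m_Y(Z^a_n(x))\le e^{o(n)}\,\nu(Z^a_n(x)),
\]
and the lines $\tilde x(\ell_a)$, for $\tilde x\in Z_n^a(x)$, lie within $O(e^{-cn})$ of $[\xi]\in\PP V$.
\end{lemma}

\begin{proof}
Let $j=n-o(n)$ be the last visit to $\cC$ up to time $n$. Then $\tilde x(f)=A_j^{-1}\tilde x_j(\gamma^{(j)}f)$ and $|\gamma^{(j)}f|=e^{-\sigma j+o(j)}$. The second assertion therefore follows from Lemma~\ref{l:gap}.

Let $\cA_n$ be the $\sigma$-algebra generated by $a$, $b$ and $(Q_k)_{k\le n}$. Put $h_0=H(Q_1\mid\cA_0)$. By the ergodic theorem,
\[
-\tfrac1n\log\bP(Q_1,\dots,Q_n\mid\cA_0)\to h_0 .
\]
Next, $-\log\bP(Q_0,\dots,Q_n\mid a)=\sum_{k=0}^nI_k\circ T^k$, where $I_k$ is the information of $Q_0$ given $Q_{-k},\dots,Q_{-1}$ and $(\gamma_i)_{i>-k}$. The $I_k$ converge to the information of $Q_0$ given $\cA_{-1}$, and $\sup_kI_k$ is integrable. Breiman's proof of the Shannon--McMillan--Breiman theorem thus gives
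\[
\nu(Z_n^a(x))\ge\bP(Q_0,\dots,Q_n\mid a)=e^{-h_0n+o(n)} .
\]

It remains to show that adding $\eta$ to $\cA_0$ does not change the conditional law of $Q_1,\dots,Q_n$. Let $\bar\eta$ be the value of $\eta$ at the last visit to $\cC$ at a time $\le0$. By \eqref{e:rank1} for negative times, $[\bar\eta]$ is $\cA_0$-measurable. Write $\bar\eta=r\eta^*$, with $\eta^*$ an $\cA_0$-measurable vector and $r\in\R^\times$. The ratio $(r\circ T^n)/r$ is $\cA_n$-measurable. So for each unitary character $\psi$ of $\R^\times$,
\[
\|\bE(\psi(r)\mid\cA_n)\|_2=\|\bE(\psi(r\circ T^n)\mid\cA_n)\|_2=\|\bE(\psi(r)\mid\cA_0)\|_2 .
\]
Hence $\bE(\psi(r)\mid\cA_n)=\bE(\psi(r)\mid\cA_0)$. That is, $r$ is independent of $\cA_n$ given $\cA_0$.
\end{proof}

\section{Conditional measure lemmas}\label{s:cond}

Let $m_z$ be the leafwise measure of $\nu_b$ on the unstable leaf (see \cite{EL}). It is a Radon measure on $W$, defined up to a scalar, which depends only on $(b,x)$. It has $0$ in its support and restricts to $m_Y$ on the plaque. We have $m_{z_n}\propto D_nm_z$, and $m_{z+w}$ is proportional to the translate of $m_z$ by $-w$ for $m_z$-almost every $w$.

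Let $\hat m_z$ be the image of $m_z$ under the chart $w\mapsto[\xi+w]$ onto $O_z=\{[y]\in\PP V:\ip y\eta\ne0\}$. For $v\in W$ put
\[
h_v(y)=y+\ip y\eta v+\ip yv\eta .
\]
These maps preserve $O_z$ and form a nilpotent group, with
\[
h_vh_{v'}=h_{v+v'+\frac12\ip{v'}v\eta},\qquad A_nh_vA_n^{-1}=h_{D_nv}.
\]
The last map is formed at $z_n$. Let
\[
U(z)=\{v\in W:\ h_v\hat m_z\propto\hat m_z\}.
\]
In the chart, $h_v$ is $w\mapsto w+v+\ip{\xi+w}v\eta$, so $U$ does not depend on $a$. It is constant along unstable leaves, and $U(z_n)=D_nU(z)$. The recurrence arguments in the next proof are standard; compare \cite{KS}.

\begin{lemma}\label{l:U}
Suppose that $\nu$ is not affine. Then, almost surely, $U$ is a linear subspace, $m_z$ is invariant under translation by $U$, and
\begin{equation}\label{e:perp}
\ip{\xi+w}u=0\qquad\text{for all }w\in\supp m_z,\ u\in U.
\end{equation}
In particular $F(z)=x+\Hom(\R^2,U)$ is a sheet.
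\end{lemma}

\begin{proof}
The $h_v$ with $v\in U$ form a closed group, whose identity component corresponds to a subspace $U^0$. The infimum of $\|v\|_x$ over $U\setminus U^0$ is positive. If it were finite, it would tend to $0$ along the backward orbit, contradicting recurrence. So $U=U^0$.

An equivariant subspace is compatible with the Oseledets splitting. By Lemma~\ref{l:gap} and ergodicity, either $\eta\in U$ almost surely, or $U\subset\xi^\perp$ almost surely. The proportionality factor defines a character of $U$, which is equivariant. Since $D_{-n}v\to0$, recurrence to a set where its derivative is bounded shows that it is trivial.

If $\eta\in U$, then $m_z$ is invariant under translation by $\R\eta$. So $\nu_b$ is $N_b$-invariant, and $\nu$ is affine by Lemma~\ref{l:N}. Hence $U\subset\xi^\perp$. Applying this at $z+w$ gives \eqref{e:perp}, so $h_u$ acts on $\supp m_z$ as translation by $u$. Then $U\subset\supp m_z$, and \eqref{e:perp} shows that $U$ is isotropic.
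\end{proof}

\emph{From now on $\nu$ is not affine.}

\head{Two projections.} Let $\lambda_a$ be the image of $\nu|_\cC$ under $x\mapsto x(\ell_a)\in\PP V$. Take a second, independent future $a'$. Then $x(\ell_{a'})=[\xi+t\eta]$, where $t=t(b,a,a')\neq0$.

A \emph{pair} is $q=(z,u)$ with $x\in\cC$ and $u\in U\cap\cP_0(z)$. We measure pairs by $\bP$ times Lebesgue measure in $u$. To a pair we attach the transvection
\[
\tau_q(y)=y+t^{-1}\ip y\theta\,\theta,\qquad\theta=t\eta+u .
\]
By \eqref{e:perp}, for $w\in\supp m_z$,
\begin{equation}\label{e:tau}
\tau_q(\xi+w)=\xi+w+t\eta+u,\quad\text{which spans }(x+w+u)(\ell_{a'}).
\end{equation}

Normalize Radon measures on $V$ so that a fixed compactly supported bump function, positive at $0$, has integral one. Fix a metric for the vague topology. Say that a measure $\lambda$ on $\PP V$ \emph{follows} $z$ if the distance between $m_{z_k}$ and the measure $A_k\lambda$, read in the chart $w\mapsto[\xi_k+w]$, tends to $0$ along a set of $k\ge0$ of density one.

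\begin{lemma}\label{l:zoom}
For almost every $a'$ and almost every pair $q=(z,u)$, both $\lambda_a$ and $\tau_q^{-1}\lambda_{a'}$ follow $z$.
\end{lemma}

\begin{proof}
We treat the second measure. For the first, take $a'=a$, $u=0$ and $\tau=1$ below. Fix $a$, $a'$, a plaque $Y$ and $u\in U$, so that $\tau=\tau_q$ is fixed. Write $m=m_Y$. Let $\lambda$ be the finite measure on the leaf obtained from $\tau^{-1}\lambda_{a'}$ by the chart. Cells are those of the future $a$. We claim that
\begin{equation}\label{e:dom}
\lambda(\cP_k)\ge e^{-o(k)}m(\cP_k)
\end{equation}
at $m$-almost every point $x$ with $x+u\in Y$.

For large $k$ there is $j\in[k,2k]$ such that $\cP_0(z_j)$ contains a ball of fixed radius. Hence $\cP_k$ contains the ball of radius $e^{-5\sigma k}$ about $x$. Translation by $u$ preserves $m$, so Lemma~\ref{l:info} applies at $(b,a',x+u)$. Let $E\subset Y$ be a set on which both facts hold uniformly.

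Put $n=\lceil6\sigma k/c\rceil$, and consider the $n$-cylinders of $a'$ which meet $(E\cap\cP_k)+u$. By \eqref{e:tau} and Lemma~\ref{l:info}, their images under $y\mapsto y(\ell_{a'})$ lie in $\tau[\xi+\cP_k]$ for large $k$. Summing the inequality of that lemma over them gives $m(E\cap\cP_k)\le e^{o(k)}\lambda(\cP_k)$. By martingale convergence, $m(E\cap\cP_k)/m(\cP_k)\to1$ almost everywhere on $E$. This proves \eqref{e:dom}.

Fix $J$, and form the Hellinger affinity
\[
\beta_k=\sum_{\cP}\sqrt{m(\cP\mid\cP_{k-J})\,\lambda(\cP\mid\cP_{k-J})}\le1,
\]
where $\cP$ runs over the cells of level $k+J$. Let $i,k\ge J$ range over one residue class modulo $2J$. Then
\[
\sqrt{\lambda(\cP_{k+J})/m(\cP_{k+J})}\ \Big/\prod_{i\le k}\beta_i,
\]
read as $0$ once the numerator vanishes, is a nonnegative supermartingale for $m$. So it is almost surely bounded, and \eqref{e:dom} gives $\prod_{i\le k}\beta_i\ge e^{-o(k)}$. Hence $\beta_k\to1$ along a set of density one. Along this set, $D_k\lambda$ and $m_{z_k}$ induce distributions on the level $J$ cells of $\cP_{-J}(z_k)$ whose total variation distance tends to $0$.

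Finally, as $J\to\infty$, the sets $\cP_{-J}$ exhaust $W$ and the level $J$ cells shrink to points. So for each $\epsilon>0$ there are $J$, $\delta>0$ and a set of points $z$ of measure at least $1-\epsilon$ on which total variation distance less than $\delta$ implies vague distance less than $\epsilon$. The ergodic theorem completes the proof.
\end{proof}

\section{A covering argument}\label{s:cover}

Fix typical futures $a$ and $a'$. Cylinders refer to $a$. Let $d=\dim U$, and let $\chi\ge0$ be the sum of the exponents of $D_n$ on $U$.

\begin{proposition}\label{p:cover}
Off a small set of points $(b,x)$ with $x\in\cC$, the following holds. As $x$ ranges over one $n$-cylinder, the subspaces $x(\ell_{a'})+U$ can be covered by $e^{o(n)}$ sets of diameter $e^{-cn}$.
\end{proposition}

Choose a compact bounded set $\cG\subset\{x\in\cC\}$ of typical points, with $\bP(\cG)>0$, on which $\xi,\eta,U$ and $m_z$ are continuous. We also require that, uniformly on $\cG$, as $j\to\infty$ through visits to $\cC$,
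\begin{equation}\label{e:G}
\|A_j^{\pm1}\|=e^{\sigma j+o(j)},\qquad|\det D_j|_U|=e^{\chi j+o(j)},\qquad\|D_j^{-1}\|\to0 .
\end{equation}

Discard a small set of pairs, so that $z$, $u$ and $t^{\pm1}$ are bounded and all almost sure estimates are uniform. There is then a sequence $\epsilon_n\to0$ such that, for every pair, both distances in Lemma~\ref{l:zoom} are less than $\epsilon_n$ at all but $o(n)$ times $k\le n$. Call $k\in[\sqrt n,n]$ \emph{good} for $q$ if both are less than $\epsilon_n$ and $z_k\in\cG$.

A \emph{class} consists of the pairs for which $x$ lies in a given $n$-cylinder and $(\xi,\eta,t,u)$ lies in a given cube of side $1/n$. Each cylinder gives polynomially many classes. If $k$ is good for one member of a class, then all members have the same matrix $A_k$. We put
\[
R_k(q,\tilde q)=A_k\tau_q^{-1}\tau_{\tilde q}A_k^{-1},
\quad\text{so that}\quad
R_k(\tilde q,\hat q)=R_k(q,\tilde q)^{-1}R_k(q,\hat q).
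\]

\begin{lemma}\label{l:key}
Let $q,\tilde q$ lie in one class, let $k$ be good for both, and suppose that $R=R_k(q,\tilde q)$ has norm at most $2$. Then $R=h_v+o(1)$ as $n\to\infty$, where $v\in U(z_k)$ and $|v|\le C_0=C_0(\cG)$.
\end{lemma}

\begin{proof}
Take any sequence of such data with $n\to\infty$. Pass to a subsequence along which $R$ converges, $z_k\to z_*$ and $\tilde z_k\to\tilde z_*$. By continuity on $\cG$, it suffices to show that $\lim R=h_v$ with $v\in U(z_*)$.

Let $\iota$ be the common sign of $t$ and $\tilde t$. Put $\theta'=|t|^{-1/2}A_k\theta$, $\theta''=|\tilde t|^{-1/2}A_k\tilde\theta$ and $r=\ip{\xi_k}{\theta'}$. Then $|r|\to\infty$ and $\theta'/r\to\eta_*$, by \eqref{e:rank1}. Write $\theta''=\beta\theta'+\delta$ with $\ip{\xi_k}\delta=0$. Since $A_k$ preserves the form and $q,\tilde q$ lie in one class, we have $\beta\to1$ and $s:=\ip{\theta''}{\theta'}\to0$. Multiplying out the two transvections gives
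\[
\iota(R-1)y=B\ip y{\theta'}\theta'+\beta\ip y{\theta'}\delta+(\beta-\iota s)\ip y\delta\theta'+\ip y\delta\delta,
\]
with $B=\beta(\beta-\iota s)-1$. For $y=\xi_k$ the right side is $Br\theta'+\beta r\delta$. Pairing with $\xi_k$ shows that $Br^2$ is bounded, and then $r\delta$ is bounded. Along a subsequence, $\iota Br^2\to B_*$ and $\iota r\delta\to v_0$. Here $\ip{v_0}{\eta_*}=\lim\iota s=0$. So $R\to h_v$ with $v=v_0+\frac12B_*\eta_*$.

Applying \eqref{e:rank1} to $\tilde\eta$ shows that $[\tilde\eta_*]=[\eta_*]$. Thus $z_*$ and $\tilde z_*$ have the same open set $O$. Since $k$ is good, we have vague convergence on $O$, up to scalars:
\[
A_k\lambda_a\to\hat m_{z_*},\qquad A_k\lambda_a\to\hat m_{\tilde z_*},
\]
\[
A_k\tau_q^{-1}\lambda_{a'}\to\hat m_{z_*},\qquad A_k\tau_{\tilde q}^{-1}\lambda_{a'}\to\hat m_{\tilde z_*}.
\]
The first line gives $\hat m_{\tilde z_*}\propto\hat m_{z_*}$. Since $A_k\tau_q^{-1}=RA_k\tau_{\tilde q}^{-1}$, the second gives $h_v\hat m_{\tilde z_*}\propto\hat m_{z_*}$. Hence $v\in U(z_*)$.
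\end{proof}

\begin{lemma}\label{l:pieces}
Let $\epsilon>0$. For large $n$, each class splits into at most $e^{\chi n+O(\epsilon n)}$ pieces with the following property. For each piece there is a time $k\ge(1-\epsilon)n$, good for all its members, such that $\|R_k(q,\tilde q)\|\le2$ for all $q,\tilde q$ in the piece.
\end{lemma}

\begin{proof}
Fix a large $J$. For each pair put $k_0=0$, and let $k_{i+1}$ be the first good time $\ge k_i+J$, as long as there is one. Call the step from $k_i$ to $k_{i+1}$ \emph{long} if it exceeds $2J$. The first step is long.

At least half of a long step is an interval, of length at least $J$, without good times. All but $o(n)$ visits to $\cG$ are good. So by the ergodic theorem, if $J$ and then $n$ are large, the long steps have total length at most $\epsilon n$, and the last $k_i$ is at least $(1-\epsilon)n$. For large $J$ there are at most $e^{\epsilon n}$ possible sequences $(k_i)$. Split the class according to this sequence.

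We now subdivide inductively. At time $0$ we have $R_0=1+O(1/n)$. Suppose that $\|R_k\|\le2$ on a piece, where $k=k_i$, and let $k+j=k_{i+1}$. Fix $q$ in the piece.

If the step is long, cover the bounded set of matrices $R_k(q,\cdot)$ by $e^{O(j)}$ sets of diameter $e^{-4\sigma j}$. If $\tilde q,\hat q$ fall in one such set, then $R_k(\tilde q,\hat q)=1+O(e^{-4\sigma j})$. By \eqref{e:G}, $\|R_{k+j}(\tilde q,\hat q)\|\le2$.

If the step is not long, then $j\le2J$, and Lemma~\ref{l:key} gives $R_{k+j}(q,\tilde q)=h_{\tilde v}+o(1)$. Here $\tilde v$ lies in the image under $D_j(z_k)$ of the ball of radius $C_0$ in $U(z_k)$. Choose $\delta_0=\delta_0(\cG)$ so that $|v|\le\delta_0$ implies $\|h_v\|\le3/2$. By \eqref{e:G}, if $J$ is large, this ellipsoid can be covered by $e^{(\chi+\epsilon)j}$ sets of diameter $\delta_0$. Suppose that $\tilde v,\hat v$ lie in one such set. Since $U$ is isotropic, $R_{k+j}(\tilde q,\hat q)=h_{\hat v-\tilde v}+o(1)$, which has norm at most $2$.

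Multiplying the costs of all the steps proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cover}]
Consider one piece, with its time $k$. For $q,\tilde q$ in it, \eqref{e:rank1} gives
\[
\tau_q^{-1}\tau_{\tilde q}\tilde\xi=\tilde\rho_k^{\,-1}A_k^{-1}R_k\tilde\xi_k\in\R\xi+O(e^{-2ck}).
\]
So the points $[\tau_q\xi]=[\xi+t\eta+u]$ of a piece form a set of diameter $O(e^{-2ck})$. If $(z,u)$ and $(z,\tilde u)$ both lie in the piece, then $R_k\xi_k=\xi_k+D_k(\tilde u-u)$. So for fixed $z$, the piece contains a set of $u$ of volume at most $e^{-\chi n+O(\epsilon n)}$.

Off a small set of $z$, the vectors $u$ for which $(z,u)$ was not discarded have volume bounded below. Then so do the tuples $(u_0,\dots,u_d)$ of such vectors which span a simplex of volume at least some fixed $\delta>0$. Each $z$ therefore gives rise, through these tuples, to at least $e^{(d+1)\chi n-O(\epsilon n)}$ tuples of pieces. The whole cylinder has at most $e^{(d+1)\chi n+O(\epsilon n)}$ tuples of pieces.

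The vectors $\xi+t\eta+u_i$ form a uniformly nondegenerate basis of $x(\ell_{a'})+U$. So two points which give rise to the same tuple of pieces have subspaces within $O(e^{-2c(1-\epsilon)n})$ of each other. An $\frac12e^{-cn}$-separated family of subspaces thus has at most $e^{O(\epsilon n)}$ members. Since $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

\section{The conditional measures are Lebesgue}\label{s:leb}

\begin{proposition}\label{p:leb}
Almost surely, $m_z$ is Lebesgue measure on $U(z)$. Off a small set, the sheets $F(z)$ form a set of upper box dimension zero.
\end{proposition}

\begin{proof}
Fix three typical futures $a,a',a''$. The subspaces $x(\ell_{a'})+U$ and $x(\ell_{a''})+U$ intersect in $U$. Together with the line $x(\ell_a)$, they determine $x$ modulo $U$ up to a scalar, and the area fixes the scalar up to sign. This reconstruction is locally Lipschitz. So by Proposition~\ref{p:cover} and Lemma~\ref{l:info}, there is a set $E$ of points $(b,x)$, of nearly full measure in $\{x\in\cC\}$, such that:
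\begin{itemize}
\item[(i)] on each $n$-cylinder, the sheets of the points of $E$ are covered by $e^{o(n)}$ sets of diameter $O(e^{-cn})$;
\item[(ii)] $m_Y(Z)\le e^{o(n)}\nu(Z)$ whenever the $n$-cylinder $Z$ meets $E\cap Y$.
\end{itemize}

Suppose that $m_z$ is not carried by $U$. By equivariance, this is already visible on plaques, with positive probability. So if $E$ is large enough, there are $\delta>0$ and a set $\mathcal Y$ of plaques of positive measure with the following property. For $Y\in\mathcal Y$, the couples $(x,x+w)$ in $E\cap Y$ with $\operatorname{dist}(w,U)\ge\delta$ have $m_Y\times m_Y$-measure at least $\delta$.

The two sheets of such a couple determine $\ell_b$ in a Lipschitz way, since $\ell_b$ is the kernel of their difference $\det(\cdot,e_b)w$ modulo $U$. By (ii), the couples of $n$-cylinders which contain such a couple from a given $Y$ have $\nu\times\nu$-measure at least $e^{-o(n)}$. By (i), one couple of cylinders can serve at most $e^{o(n)}$ values of $\ell_b$ which are $e^{-cn}$-separated. Hence the lines $\ell_b$ with $Y\in\mathcal Y$ form a set of upper box dimension zero. This set has positive $\kappa^+$-measure, which contradicts \eqref{e:frost}.

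So $m_z$ is carried by $U$, and it is Lebesgue by Lemma~\ref{l:U}. In particular $F$ is constant on each plaque. Repeat the count with single points in place of couples and $F$ in place of $\ell_b$. This gives the second assertion on $\{x\in\cC\}$. Countably many such charts cover $\supp\nu$, and a change of marking alters $F$ by one of countably many linear maps. So the assertion holds in general.
\end{proof}

\section{Arithmetic properties of the sheets}\label{s:arith}

For a sheet $F=x+\Hom(\R^2,K)$, put $L=x(\R^2)+K$. Then $K$ is the radical of the form on $L$. The sheet is determined by $L$ and the area preserving isomorphism $\bar x:\R^2\to L/K$.

\begin{proposition}\label{p:atom}
The law of $F(z)$ has an atom.
\end{proposition}

\begin{proof}
For quantities depending on $n$, write $\approx$ if their distance decays faster than every exponential in $n$. By Liouville's inequality \cite[Theorem 1.5.21]{BG}, distinct algebraic points of a projective space, of bounded degree and logarithmic height $O(n)$, are at least $e^{-O(n)}$ apart. Comparing consecutive values of $n$ gives:
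\begin{itemize}
\item[$(*)$] if $\zeta\approx\zeta_n$, where $\zeta_n$ is such a point for every large $n$, then $\zeta=\zeta_n$ for large $n$.
\end{itemize}

Fix two typical plaques $Y,Y'$, with pasts $b,b'$ and sheets $F,F'$. We will show that $L$, $L'$ and $\bar x'\bar x^{-1}$ are defined over $\overline\Q$. Then $F'$ lies in a countable set determined by $F$, and Fubini's theorem finishes the proof.

\emph{Many trajectories end near the same sheets.} A \emph{sample} is $(a,x,x')$, with $a$ a random future and $x,x'$ drawn from $m_Y,m_{Y'}$. It gives the points $z=(b,a,x)$ and $z'=(b',a,x')$. Let $\cG'$ be a bounded set of measure greater than $0.9$ on which \eqref{e:frost} holds and whose sheets have upper box dimension zero. Restrict to a set of samples of positive probability on which all almost sure estimates are uniform.

For large $n$, each sample has a time $j\in[n,2n]$ with $z_j,z'_j\in\cG'$. By the pigeonhole principle, there is a set $E_n$ of samples, of probability $e^{-o(n)}$, on which $j$ is constant and $F(z_j),F(z_j')$ are constant up to $\approx$.

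\emph{General position.} Fix $\epsilon>0$ much smaller than $c$. Each of the following events meets $E_n$ in a set of exponentially small probability, uniformly in the given line or hyperplane:
\begin{itemize}
\item[(1)] $\ell_a$ is within $e^{-\epsilon n}$ of a given line;
\item[(2)] $\ell_{b_j}=\gamma^{(j)}\ell_b$ is within $e^{-\epsilon n}$ of a given line;
\item[(3)] $\xi$ is within $e^{-\epsilon n}$ of a given hyperplane of $L$, or $\xi'$ of one of $L'$.
\end{itemize}
For (1), use \eqref{e:frost}. For (2), note that $\gamma^{(j)}\ell$ is within $O(|\rho_j|^{-1})$ of $\gamma^{(j)}\ell_b$ for all $\ell$ outside an arc of $\kappa^+$-measure less than $1/2$. By stationarity of $\kappa^+$, the probability is at most twice the $\kappa^+$-measure of an arc of length $O(e^{-\epsilon n})$, and \eqref{e:frost} applies.

For (3), let $\psi$ be a unit functional defining the hyperplane. If $\|\psi|_K\|\ge e^{-\epsilon n/2}$, use that $m_Y$ has bounded density on $K$. Otherwise the event confines $\ell_a$ to an arc of length $O(e^{-\epsilon n/2})$.

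We can therefore choose successively samples in $E_n$, with superscripts $i=0,1,\dots,\max(3,\dim L)$, as follows. The lines $\ell_{a^i}$ are $e^{-\epsilon n}$-separated, and so are the lines $\ell_{b^i_j}$. For $1\le i\le\dim L$, the vector $\xi^i$ is at least $e^{-\epsilon n}$ from the span of $\xi^1,\dots,\xi^{i-1}$, and likewise for the primed vectors. The lines $\ell_{b'^i_j}$ are then also separated, because $\ell_{b_j'}$ is within $O(|\rho_j\rho'_j|^{-1})$ of $\ell_{b_j}$.

\emph{Approximate stabilizers.} Let $A^i$ and $\gamma^i$ be the values of $A_j$ and $\gamma^{(j)}$ for the $i$th sample. For $i\ge1$ put $B_i=(A^i)^{-1}A^0\in\Delta$ and $\phi_i=(\gamma^i)^{-1}\gamma^0$. All these matrices have norm $e^{O(n)}$, so $B_iF\approx F\phi_i$. Hence there is a real matrix $\tilde B_i\approx B_i$ with $\tilde B_iF=F\phi_i$.

By \eqref{e:rank1}, both $B_i$ and $\tilde B_i$ are multiples of operators of the form
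\[
y\mapsto\ip{\eta^0_j}{\eta^i_j}\ip{\xi^0}y\,\xi^i+O(e^{-2cn}|y|).
\]
Here $\ip{\eta_j^0}{\eta_j^i}\approx\det(e_{b_j^0},e_{b_j^i})$ and $\ip{\xi^0}{\xi^i}=\det(f^0,f^i)$. Both are at least a constant times $e^{-\epsilon n}$ in absolute value. So each of the two matrices has a simple dominant eigenvalue, and maps the ball of radius $e^{-cn}$ about $[\xi^i]$ into itself as a $\frac12$-contraction. Their fixed points satisfy $w_i\approx\tilde w_i$.

The point $w_i$ is an eigenline of an integer matrix of norm $e^{O(n)}$, for a simple eigenvalue. So it is algebraic, of bounded degree and logarithmic height $O(n)$. The point $\tilde w_i$ lies in $\PP L$, because $\tilde B_i$ preserves $L\ni\xi^i$. It projects to $\bar x(\ell_i)$, where $\ell_i$ is the dominant eigenline of $\phi_i$. This line is within $O(e^{-cn})$ of $\ell_{a^i}$.

By general position, the span of $w_1,\dots,w_{\dim L}$ is $\approx L$. By $(*)$ in Pl\"ucker coordinates, $L$ is algebraic. The same argument applies to $L'$, with points $w_i'$ and the \emph{same} lines $\ell_i$. Fix algebraic projections of $V$ onto $L/K$ and $L'/K'$. The projective class of $\bar x'\bar x^{-1}$ is $\approx$ the projective map which takes the images of $w_1,w_2,w_3$ to those of $w_1',w_2',w_3'$. By $(*)$ it is algebraic. Since $\bar x'\bar x^{-1}$ preserves area, it is itself algebraic.
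\end{proof}

\begin{proposition}\label{p:finite}
The measure $\mu$ is integral. There is a sheet $F$ with $\bP\{F(z)=F\}>0$ such that $F(z)$ lies almost surely in the countable set $\cF=\Delta F\Gamma$, and $\cF$ consists of finitely many $\Delta$-orbits. The measure $\nu$ is carried by finitely many isotropic leaves, which are permuted by $\Gamma$.
\end{proposition}

\begin{proof}
Give the orbit $\Delta F$ the weight $\pi(F)=\bP\{F(z)\in\Delta F\}$. We have $F(Tz)=A_1F(z)\gamma_1^{-1}$, and $\gamma_1$ is independent of $F(z)$. So $\pi(F)=\int\pi(F\gamma)\,d\mu(\gamma)$. By Proposition~\ref{p:atom}, the orbits of maximal weight form a finite set, and $\mu$-almost every $\gamma$ must permute it.

The union of these orbits is countable, and $G$ acts freely on sheets. So only countably many $\gamma$ preserve this union, and $\mu$ is purely atomic. Choose an atom $F$ in the union. By ergodicity, $F(z)\in\Delta F\Gamma$ almost surely.

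The group $\Gamma_0=\{\gamma\in\Gamma:F\gamma\in\Delta F\}$ has finite index in $\Gamma$. If $BF=F\gamma$ with $B\in\Delta$, then $B$ acts on $L/K$ as $\bar x\gamma\bar x^{-1}$. So the eigenvalues of $\gamma$ are algebraic integers. Every element of $\Gamma$ has a power in $\Gamma_0$, so $\mu$ is integral.

If another sheet of $\cF$ meets $F(z)$, it has a different subspace $K$ of the same dimension. It therefore meets the plaque of $z$ in a null set. So $\nu$-almost every point lies on exactly one of the countably many leaves modelled on $\cF$. The argument of maximal weight, applied to these leaves, proves the last assertion.
\end{proof}

Let $\Lambda=\{B\in\Delta:BF\in F\Gamma\}$. This group preserves $L$ and $K$, and acts on $L/K$ as $\Gamma_0$.

\begin{proposition}\label{p:field}
The subspaces $L$ and $K$ are defined over $\kk$. If $K_\Q$ is the smallest rational subspace containing $p(K)$, then
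\[
[\kk:\Q]+\dim K_\Q\le g .
\]
\end{proposition}

\begin{proof}
Consider typical points $z$ with $F(z)=F$. By Proposition~\ref{p:leb} and \eqref{e:frost}, the vector $\xi$ almost surely avoids any given hyperplane of $L\otimes\C$. Also $\ip{\eta'}{\eta}\neq0$ for two independent such points. By recurrence there are times $j\to\infty$, in a bounded set, with $F(z_j)=F$ and $\eta_j\to\eta$. Then $A_j\in\Lambda$, and \eqref{e:rank1} gives
\begin{equation}\label{e:proj}
\rho_j^{-1}A_j\to\ip\xi\cdot\,\eta,\qquad\rho_j^{-1}A_j^{-1}\to\ip\cdot\eta\,\xi .
\end{equation}

For large $j$, the matrix $A_j$ therefore has a single eigenvalue of largest modulus and a single one of smallest modulus, both simple. Their eigenlines lie in $L$ and tend to $[\eta]$ and $[\xi]$. They are the eigenvalues $\lambda^{\pm1}$ of $\gamma^{(j)}$. An automorphism of $\C$ which fixes $\kk$ fixes $\lambda^2+\lambda^{-2}$, so it permutes these two eigenlines. As $z$ and $j$ vary, the eigenlines span $L$. Hence $L$ and its radical $K$ are defined over $\kk$.

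Conversely, an automorphism $\varphi$ of $\C$ with $L^\varphi=L\otimes\C$ fixes the traces of $\Lambda$ on $L/K$, which are the traces of $\Gamma_0$. The adjoint trace field of a Zariski dense subgroup of $G$ does not change on passing to a subgroup of finite index \cite{V}. Since $\operatorname{tr}\operatorname{Ad}\gamma=\operatorname{tr}\gamma^2+1$, it follows that $\varphi$ fixes $\kk$. So $L$ has exactly $[\kk:\Q]$ conjugates.

Each conjugate $L^\varphi$ is preserved by $\Lambda$, and hence by the operators in \eqref{e:proj}. Suppose that some $y\in L^\varphi$ is not orthogonal to $L$. The first operator shows that $L^\varphi$ contains almost every $\eta$. The second then shows that it contains almost every $\xi$, so $L^\varphi=L\otimes\C$. Thus distinct conjugates are orthogonal.

In particular $K_\Q\otimes\C=\sum_\varphi p(K^\varphi)$ is orthogonal to every $p(L^\varphi)$. Choose one vector of $p(L^\varphi)\setminus p(K^\varphi)$ for each conjugate. Together with $K_\Q$, these span an isotropic subspace of $H^1(M;\C)$ of dimension $[\kk:\Q]+\dim K_\Q$.
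\end{proof}

\section{Proof of Theorems~\ref{t:main} and~\ref{t:structure}}\label{s:proof}

\head{The basin of $\nu$.} Fix a typical plaque $Y$, with sheet $x+\Hom(\R^2,K)$, and a set of futures of positive measure on which $f$ is bounded. Draw $x$ from $m_Y$, and draw $v$ uniformly from a small ball in $K$. Let $y$ be the surface with periods $x+\det(\cdot,f)v$. By Proposition~\ref{p:leb}, the law of $y$ given $a$ has uniformly bounded density on the sheet.

The surface $y_n=\gamma^{(n)}y$ is obtained from $x_n$ by the displacement $\det(\cdot,\gamma^{(n)}f)A_nv$, inside the sheet $F(z_n)$. By Lemma~\ref{l:gap}, its AGY norm tends to $0$. In particular, the sequence $(y_n)$ almost surely equidistributes to $\nu$.

\begin{proposition}\label{p:inv}
Suppose that $|\det B|_K|=1$ for all $B\in\Lambda$. Then $\nu$ is $\Gamma$-invariant and linear.
\end{proposition}

\begin{proof}
By hypothesis, the Lebesgue measures on the sheets of $\cF$ can be normalized invariantly under $\Delta$ and $\Gamma$. Distinct sheets meet in null sets. So the sum of these measures defines a $\sigma$-finite $\Gamma$-invariant measure $\operatorname{vol}$ on $X$. There is a constant $C_1$ such that the law of $y$ given $a$ is at most $C_1\operatorname{vol}$. The same is then true of every $y_n$.

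Let $\psi\ge0$ be continuous and compactly supported on one sheet of $\cF$ within one chart, and zero elsewhere. If $\psi(x_n)>0$, then this sheet is almost surely $F(z_n)$. So $\psi(y_n)\ge\psi(x_n)-o(1)$. By the ergodic theorem and Fatou's lemma,
\[
\int\psi\,d\nu\le\liminf_{n\to\infty}\frac1n\sum_{k=1}^n\bE\,\psi(y_k)\le C_1\int\psi\,d\operatorname{vol}.
\]

Hence $\nu=\Psi\operatorname{vol}$ with $\Psi\in L^1\cap L^\infty\subset L^2$. Stationarity says that $\Psi$ is the $\mu$-average of its translates, all of which have the same $L^2$ norm. By strict convexity they are all equal to $\Psi$. So $\nu$ is $\Gamma$-invariant, and $\nu_b=\nu$ for almost every $b$.

By Proposition~\ref{p:leb}, on each sheet $\Psi$ is then locally invariant, almost everywhere, under the translations $\det(\cdot,e_b)K$. The translations coming from two different lines $\ell_b$ span $\Hom(\R^2,K)$. So $\Psi$ is locally constant on leaves. With Proposition~\ref{p:finite}, this shows that $\nu$ is linear.
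\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
Parts (a) and (b) are contained in Propositions~\ref{p:finite} and~\ref{p:field}.

If $p(K)$ is rational, then $\Lambda$ preserves a lattice in $p(K)$ and acts trivially on $K\cap\ker p$. So Proposition~\ref{p:inv} gives (c).

If $p(K)$ is not rational, then $\kk\ne\Q$ and $\dim K_\Q\ge2$. So Proposition~\ref{p:field} gives (d).

Finally, there are countably many affine measures \cite[Proposition 1.3]{EM}, \cite{EMM}. For a measure which is not affine, $L$ is algebraic. The map $\bar x$ is determined up to sign by $L$, two elements of $\Gamma_0$ without a common complex eigenvector, and corresponding elements of $\Delta$. So only countably many sheets occur for a given $\mu$. For each such measure, the set of $(a,y)$ whose trajectory equidistributes to it has positive measure, with $y$ in one of these sheets and in one of countably many charts. These sets are disjoint for different measures, so there are only countably many.
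\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Outside the stated exception, case (d) of Theorem~\ref{t:structure} cannot occur. So $\nu$ is affine, or it is linear and $\Gamma$-invariant. In the second case its stabilizer is a closed group containing the atoms of $\mu$, and hence it contains $\supp\mu$.
\end{proof}

\end{document}
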